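\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\onto}{\twoheadrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
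\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ulim}{ulim}

\begin{document}

\title[Multiplicity one for Bianchi modular forms]{Crystalline lifts and multiplicity one for mod $p$ Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an imaginary quadratic field and $p\ge 7$ a prime which splits in $F$. We show that a representation $\rhobar:G_F\to\GL_2(\ol\F_p)$ with large image occurs in the Bianchi homology of minimal level and any Serre weight with at most its Breuil--M\'ezard multiplicity. In Fontaine--Laffaille weights, including weight two, the localized integral homology is zero or free of rank one over the crystalline deformation ring of $\rhobar$. We assume neither that $\rhobar$ is ordinary nor that it has an automorphic lift to characteristic zero.
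\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $\rhobar$ an irreducible mod $p$ representation of $G_\Q$ arising from a modular form of weight two and level prime to $p$. The multiplicity one theorem, which goes back to Mazur \cite{ma}, says that $\rhobar$ occurs only once in the Jacobian of the modular curve. Its proof uses $q$-expansions. At minimal level Diamond \cite{di} found a second approach: patching shows that the homology is free over the Hecke algebra, and the rank is then read off in characteristic zero. Over totally real fields characteristic zero remains accessible. For instance Diamond and Reduzzi \cite{dr} showed that an irreducible automorphic $\rhobar$ has automorphic crystalline lifts of large parallel weight whenever its determinant allows it.

Over an imaginary quadratic field $F$ both tools are missing. The relevant spaces are hyperbolic three-orbifolds, so there are no $q$-expansions mod $p$. Cusp forms contribute only in parallel weight, and even there many eigensystems occur only in torsion (see \cite{cd} on the problem of lifting them). Assuming a conjecture on local-global compatibility, Calegari and Geraghty \cite[Theorem 1.3]{cg} proved that the homology of weight two and minimal level is free of some rank $\mu\ge1$ over a deformation ring, and that $\mu=1$ if the homology is not torsion. The freeness results of \cite{ikm} at non-minimal level likewise assume that geometric lifts exist. In this paper we determine the rank without any such lift, and without assuming the conjecture.

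Let $p\geq7$ split in $F$ as $v\bar v$, and let $c$ denote complex conjugation. Let $\CO$ be the ring of integers of a large finite extension $E$ of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. Fix a continuous $\rhobar:G_F\to\GL_2(k)$ with prime-to-$p$ conductor $\gn$, and assume:
\begin{itemize}
\item[(H1)] the image of $\rhobar\times\rhobar^c$ contains $\SL_2(\F_p)\times\SL_2(\F_p)$;
\item[(H2)] for each $w|\gn$, either $\rhobar^{I_w}\neq0$ or $H^0(G_w,\ad^0\rhobar(1))=0$.
\end{itemize}
The second condition holds for example if $\gn$ is squarefree. For integers $a\ge0$ and $a'$ put $S^{a,a'}=\Sym^a\CO^2\otimes\det^{a'}$. A \emph{weight} is a tuple $\lambda=(a,a';b,b')$. It determines the representation $V_\lambda=S^{a,a'}\otimes S^{b,b'}$ of $\GL_2(\CO_{F,v})\times\GL_2(\CO_{F,\bar v})$, and the Hodge--Tate weights $\{a',a'+a+1\}$ at $v$ and $\{b',b'+b+1\}$ at $\bar v$. Let $R_v^\lambda$ and $R_{\bar v}^\lambda$ be the corresponding crystalline lifting rings of $\rhobar$, and let $\mu_\lambda(\rhobar)$ be the product of the Hilbert--Samuel multiplicities of their special fibres. If $a,b\le p-3$ these rings are zero or formally smooth by Fontaine--Laffaille theory, so that $\mu_\lambda(\rhobar)\le1$.

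Let $Y_0(\gn)$ be the Bianchi orbifold of level $U_0(\gn)$, let $\eta$ be the nebentypus of order prime to $p$ determined by $\det\rhobar$, and let $\gm$ be the maximal ideal of the Hecke algebra attached to $\rhobar$. We study
$$H_\lambda=H^2(Y_0(\gn),V_\lambda\otimes\eta)_\gm,$$
which Poincar\'e duality identifies with a localized first homology group. Let $R^\lambda$ be the universal ring for deformations of $\rhobar$ which are of type $R^\lambda_v$ and $R^\lambda_{\bar v}$ above $p$ and minimally ramified elsewhere (see section~\ref{notation}).

\begin{theorem}\label{main}
Suppose that $\rhobar$ satisfies {\rm(H1)} and {\rm(H2)}, and that $0\le a,b\le p-1$. Then
$$\dim_k H_\lambda/\gm H_\lambda\le\mu_\lambda(\rhobar).$$
If moreover $a,b\le p-3$ and $H_\lambda\ne0$, then $R^\lambda$ is isomorphic to the Hecke algebra of $H_\lambda$, and $H_\lambda$ is free of rank one over $R^\lambda$.
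\end{theorem}

For $\lambda=0$ this says that the first homology at $\gm$, if non-zero, is isomorphic to the minimal finite flat deformation ring. In particular the two have the same order when they are finite.

The proof has two main ingredients. The first is a substitute for the lifts of \cite{dr}. As in \cite{sc,acc}, we place the Bianchi cohomology in the boundary of a Shimura variety for $\mathrm{U}(2,2)$, and so obtain irreducible crystalline automorphic lifts of $\rhobar\oplus\rhobar^{c\vee}\ol\epsilon^{-3}$, after twisting $\rhobar$. This works best in weights which are \emph{not} parallel, and we move to such weights using Dickson invariants, as in \cite{as} and \cite[\S2]{dr}. The outcome is integral local-global compatibility at $p$ (Proposition~\ref{mcm}). The results of this kind in \cite{acc,cn} exclude imaginary quadratic fields and hold modulo a nilpotent ideal, while those of \cite{ahtw} hold up to bounded torsion.

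The second ingredient is that, for a well-chosen twist, the patched Hecke algebra of $\mathrm{U}(2,2)$ is a discrete valuation ring at each generic point of the support of the patched Bianchi homology. Multiplicity one for unitary cusp forms therefore specializes to the boundary. We deduce this from the criterion of Bella\"iche and Chenevier \cite{bc} for a reducibility ideal to be principal. The criterion requires two Selmer groups to be one-dimensional, and we achieve this by the twisting method of Mazur and Rubin \cite{mr}.

We remark that the theorem does not assert that $H_\lambda\neq0$, so it leaves Serre's conjecture over $F$ open, and that we do not treat non-split $p$. We remark also that we use Mok's classification \cite{mok}, whose remaining inputs are supplied by \cite{agikms} and \cite{hd}.

\section{Local relations}\label{local}

In this section we fix $\bar r:G_{\Q_p}\to\GL_2(k)$, with universal lifting ring $R^\square$. We let $R^{a,a'}$ be the reduced flat quotient of $R^\square$ classifying crystalline lifts with weights $\{a',a'+a+1\}$. It is zero or equidimensional of relative dimension $5$ \cite{ki1}. The reduced Emerton--Gee stack defines a closed subset $\mathcal Z\subset\Spec R^\square/\varpi$ of dimension $5$ \cite[Theorem 6.5.1]{eg}.

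The Dickson invariant $\Theta=t_1^pt_2-t_1t_2^p$ satisfies $g\Theta\equiv\det(g)\Theta \bmod p$ for $g\in\GL_2(\Z_p)$. If $D$ is a multiple of $p^{n-1}(p-1)$, multiplication by $\Theta^D$ is therefore an equivariant injection
\begin{equation}\label{dickson}
S^{b,b'}/p^n\hookrightarrow S^{b+(p+1)D,b'}/p^n.
\end{equation}

\begin{lemma}\label{theta}
Let $0\le b\le p-1$, and let $\delta$ be the multiplicity of $S^{b,b'}/\varpi$ in $S^{b+p+1,b'-1}/\varpi$. Then $\delta\ge1$, and at each generic point $z$ of $\Spec R^{b,b'}/\varpi$ we have
$$\len(R^{b+p+1,b'-1}/\varpi)_z=\delta\cdot\len(R^{b,b'}/\varpi)_z.$$
\end{lemma}

\begin{proof}
Multiplication by $\Theta$ embeds the first representation in the second. The cokernel is a principal series whose factors are the reductions of $S^{j,b'-1}$ and $S^{p-1-j,b'-1+j}$, where $1\le j\le p-1$ and $j\equiv b+2\bmod p-1$.

We use the geometric Breuil--M\'ezard theorem for $\GL_2(\Q_p)$ (\cite{ki2,pa,ht}; see \cite[\S\S8.5--8.6]{eg}). It says that the cycle of $R^{a,a'}/\varpi$ is the sum of the corresponding cycles for the Jordan--H\"older factors of $S^{a,a'}/\varpi$. Moreover the cycles of two non-isomorphic Serre weights have no common component, unless the weights are a character and its tensor product with the Steinberg representation. If $b\in\{0,p-1\}$ then $j=2$, so this exception does not arise between $S^{b,b'}/\varpi$ and another factor.
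\end{proof}

Fix $h\ge0$. We call a finite $\Z_p[G_{\Q_p}]$-module \emph{torsion crystalline} if it is a quotient of a lattice in a crystalline representation with weights in $[-h,h]$. This condition is stable under sums and subquotients, so it defines a quotient $R^{[h]}$ of $R^\square$. A lattice all of whose finite quotients are torsion crystalline is crystalline \cite{be,li}. Hence $R^{[h]}[1/p]$ is the product of the generic fibres of the crystalline rings with weights in $[-h,h]$, and is regular of dimension at most $5$ \cite{ki1}.

\begin{lemma}\label{wach}
The set $\Spec R^{[h]}/\varpi$ is contained in $\mathcal Z$.
\end{lemma}

\begin{proof}
It suffices to treat a point $r$ with values in $k'[[t]]$, where $k'$ is finite. We must show that the $(\varphi,\Gamma)$-modules $D_n$ of the $r/t^n$ come from one over $k'[[t]]((X))$. Indeed this gives a point of the Emerton--Gee stack over a reduced ring, and so a point of the reduced stack.

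After a twist, the Wach module \cite{be} of a crystalline lattice surjecting onto $r/t^n$ has as its image an $\F_p[[X]]$-lattice $N_n\subset D_n$ such that
$$X^{h'}N_n\subset\varphi^*N_n\subset N_n,\qquad(\gamma-1)N_n\subset XN_n,$$
where $h'$ depends only on $h$ and $\gamma$ generates $1+p\Z_p\subset\Gamma$. Call a lattice \emph{good} if it satisfies the first condition. There is an integer $\beta$, depending only on $h'$, such that $X^\beta N\subset N'$ for any two good lattices. So $D_n$ has finitely many good lattices, and their sum $\gN_n$ is the largest. It is stable under $\Gamma$ and under the units of $k'[[t]]$, hence under $k'[[t]]$.

Good lattices induce good lattices on submodules and quotients. Thus we can form $\gN=\varprojlim\gN_n$, its image in each $D_n$ is good, and $\gN_{n+1}\cap tD_{n+1}\subset t\gN_n$. It follows that $\gN/t\gN$ is a lattice in $D_1$. As $\gN$ has no $t$-torsion, it is free of rank two over $k'[[t,X]]$, and $\gN[1/X]$ is \'etale. Finally $(\gamma-1)X^jN_n\subset X^{j+1}N_n$ for all $j$, so $(\gamma^{p^m}-1)\gN\subset X\gN$ once $p^m>\beta$. This implies that the action of $\Gamma$ is continuous \cite[Appendix D]{eg}.
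\end{proof}

We also need to keep track of Hodge--Tate weights in dimension four. Rings of the following kind are studied more generally in \cite{we,ahtw}. Fix a four-dimensional pseudocharacter of $G_{\Q_p}$ over $k$ and a set $\mathbf h$ of four integers. In the spectrum of its universal deformation ring, let $\Spec P^{\mathbf h}$ be the reduced closure of the traces of the crystalline representations with weights $\mathbf h$.

\begin{lemma}\label{sen}
Every $\Qpbar$-point of $P^{\mathbf h}$ is the trace of a semisimple crystalline representation with weights $\mathbf h$.
\end{lemma}

\begin{proof}
The quotient of $P^{\mathbf h}[[G_{\Q_p}]]$ by the kernel of the pseudocharacter is finite over $P^{\mathbf h}$ \cite{we}. It embeds in the product of the endomorphism rings of the semisimple representations used to define $P^{\mathbf h}$, so by compactness its finite quotients are torsion crystalline. The semisimple representation at any $\Qpbar$-point is a module over this algebra, and is therefore crystalline with bounded weights.

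Locally on the rigid generic fibre, the pseudocharacter becomes the trace of a family of representations after a finite surjection and a blow-up \cite[Lemma 7.8.11]{bc}. The Sen polynomial of that family is analytic and takes finitely many values. So the weights are constant on each irreducible component, and each component contains a point with weights $\mathbf h$.
\end{proof}

\section{Lifting to characteristic zero}\label{lifting}

In section~\ref{existence} we construct the four-dimensional lifts. In sections~\ref{compat} and~\ref{patching} we use them to control the patched Bianchi homology.

\subsection{Notation}\label{notation}
We follow the normalizations of \cite{acc}, so the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We enlarge $\CO$ whenever convenient. For a representation $\rho$ of $G_F$ we put $\rho^\perp=\rho^{c\vee}\otimes\epsilon^{-3}$.

For $w\nmid p$ the lifting ring $R_w^\square$ of $\rhobar|_{G_w}$ is reduced, flat and equidimensional of relative dimension $4$ \cite{sh}. If $w\nmid\gn$, a lift is \emph{minimal} if it is unramified. If $w|\gn$, we require its determinant on $I_w$ to have order prime to $p$; when $\rhobar^{I_w}\ne0$ we also require its $I_w$-invariants to be a free summand of rank one. By (H2) the minimal lifts are classified by a formally smooth quotient $R_w^{\min}$ of relative dimension $4$ (cf.\ \cite[\S2.4]{cht}). Reduction preserves Swan conductors. So a lift in characteristic zero with this determinant on $I_w$ and conductor dividing $\gn$ is minimal, and has the same conductor as $\rhobar$.

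Let $U=U_0(\gn)$. Throughout, $U'=\prod_wU'_w$ is an open subgroup of $U$ with $U'_w=U_w$ for $w|p\gn$. For a continuous representation $W$ of $\GL_2(\CO_{F,p})$ on a finitely generated $\CO$-module we write
$$H^j(U',W)=H^j(Y_{U'},W\otimes\eta)_\gm.$$
This vanishes unless $j\in\{1,2\}$, because $\rhobar$ is irreducible. In particular $H^2(U',\,\cdot\,)$ is right exact. Since $p$ splits in $F$, the Hecke algebra $\T$ of $H^2(U',W)$ carries a deformation $\rho_\T$ of $\rhobar$ with the usual characteristic polynomials at good primes, and with no nilpotent ideal \cite[\S6]{cgh}. (Right exactness reduces this to constant coefficients at deeper level.)

The group $\GL_4(F)$ has no element of order $p$, so all our orbifolds have stabilizers of order prime to $p$. To apply results stated for neat level, one passes to a normal neat subgroup of index prime to $p$, using a split prime whose order mod $p$ exceeds $4$.

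We shall need twists. Given $t\in\Z$, choose a character $\psi_0$ of $G_F$ which is crystalline with weights $t$ at $v$ and $0$ at $\bar v$. Let $\Sigma_0$ consist of $p$ and the rational primes at which $F$, $\rhobar$ or $\psi_0$ ramifies. Let $e$ be a large prime. By the Chebotarev theorem there is a Dirichlet character $\psi_1$ of order $(p-1)e$, whose conductor is a prime $\ell_1\notin\Sigma_0$ split in $F$, such that $e$ divides the order of $\psi_1(\ell)$ for all $\ell\in\Sigma_0$. We put
$$\psi=\psi_0\psi_1,\qquad \bar r=\rhobar\psi\oplus(\rhobar\psi)^\perp.$$
For $w|\ell\in\Sigma_0$, the eigenvalues of a Frobenius lift on the two summands are the products of $\psi_1(\mathrm Nw)$, respectively $\psi_1(\mathrm Nw)^{-1}$, with elements of a finite field $k_0$ independent of $e$. We take $e$ prime to $|k_0^\times|$, so that the two sets of eigenvalues are disjoint, even modulo $k_0^\times$.

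Since $\SL_2(\F_p)$ is perfect, (H1) and the inertia group at $\ell_1$ give the following. For any $g_1,g_2\in\SL_2(\F_p)$ and $\omega\in k^\times$ of order dividing $(p-1)e$, there is $\tau\in G_F$ with
\begin{equation}\label{elements}
\bar r(\tau)=\omega g_1\oplus \omega^{-1}g_2 ,
\end{equation}
and $\tau$ can be chosen to act trivially on any given solvable extension of $\Q$ unramified at $\ell_1$.

\subsection{Existence of lifts}\label{existence}
Let $\wt G=\mathrm{GU}(2,2)$. Its Siegel parabolic $P$ has Levi factor $\mathbf G_m\times\mathrm{Res}_{F/\Q}\GL_2$ and unipotent radical $N$ of dimension $4$. Put $N_0=N(\Z_p)$. Given $U'$, choose $\wt U=\prod\wt U_\ell$ to be hyperspecial at $p$ and at all good primes. At the other primes we choose $\wt U_\ell$ to have an Iwahori factorization relative to $P$ with Levi part $\Z_\ell^\times\times U'_\ell$. We take it small enough that the character of $U'_\ell$ given by $\eta$ and $\psi\circ\det$ extends trivially across the other factors, and we include these characters in all coefficient systems without comment.

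Let $X$ be the Shimura variety of level $\wt U$. It has dimension $4$. As $\wt U$ has full similitude group, $X$ is also the locally symmetric space for $\mathrm U(2,2)$. Let $X_P$ be the part of the Siegel stratum of its Borel--Serre boundary indexed by the identity double coset; this is a torus bundle over $Y_{U'}$.

We identify the cohomology of $Y_{U'}$ with its twist by $\psi$. For a representation $\wt V$ of $\GL_4(\Z_p)$, let $\CH^j(\wt V)$ denote $H^j(N_0,\wt V)$ with this twist removed. The Leray spectral sequence has two columns, so it gives exact sequences
\begin{equation}\label{leray}
0\to H^2(U',\CH^{j-2}(\wt V))\to H^j(X_P,\wt V)_\gm\to H^1(U',\CH^{j-1}(\wt V))\to0.
\end{equation}
We label an irreducible algebraic representation of $\GL_4$ by the associated Hodge--Tate weights $\mathbf h=\{h_1<h_2<h_3<h_4\}$ at $v$. If $\wt V$ is a lattice in it, Kostant's theorem says that $\bigoplus_j\CH^j(\wt V)[1/p]$ is the sum of the six $V_\lambda[1/p]$ for which
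\begin{equation}\label{kostant}
\mathbf h=\{a'+t,\,a'+t+a+1\}\sqcup\{2-b'-b,\,3-b'\}.
\end{equation}
The degree is $j=2$ exactly when one pair lies between the members of the other. We call an algebraic representation \emph{asymmetric} if all its constituents satisfy $h_1+h_4\ne h_2+h_3$. All the weights $\lambda$ which occur then have $a\ne b$.

For $\ell\in\Sigma_0\setminus\{p\}$ let $u_\ell$ be the Hecke operator of the scalar $\ell^{\pm1}\in\GL_2(F\otimes\Q_\ell)$, with the sign for which it contracts $N$. Restriction to $X_P$ carries the unramified Hecke operators and the $u_\ell$ to Hecke operators for $\GL_2$ \cite[\S2.1]{acc}. Let $\gM$ be the pullback of $\gm$; its residual representation is $\bar r$.

By \eqref{elements} there are infinitely many split primes $\ell\equiv1\bmod p$ at which $\bar r$ has four distinct Frobenius eigenvalues. Thus $\bar r$ is decomposed generic, and by \cite{cs,ko} (see \cite[\S2.1]{cn}) we have, with any coefficients,
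\begin{equation}\label{vanishing}
H^j(X,\,\cdot\,)_\gM=0\ \text{ for }j<4,\qquad H^j_c(X,\,\cdot\,)_\gM=0\ \text{ for }j>4.
\end{equation}
Only the Siegel stratum contributes to the localized boundary cohomology \cite[Theorem 2.4.2]{acc}. Hence restriction is a surjection
\begin{equation}\label{onto}
H^4(X,\,\cdot\,)_\gM\onto H^4(X_P,\,\cdot\,)_\gm .
\end{equation}

\begin{proposition}\label{lifts}
Let $\wt V$ be a lattice in an asymmetric representation. Then $H^*(\partial X,\wt V)_\gM$ is torsion and $H=H^4(X,\wt V)_\gM$ is torsion-free. The contribution to $H\otimes\Qpbar$ of each irreducible summand of $\wt V[1/p]$ has the form
$$\bigoplus_\Pi W_\Pi\otimes\bigotimes_\ell J_\ell(\Pi),\qquad\dim W_\Pi=6.$$
Here $\Pi$ runs over distinct regular algebraic conjugate self-dual cuspidal representations of $\GL_4$ over $F$, whose Galois representations $r_\Pi$ are crystalline lifts of $\bar r$. The space $J_\ell(\Pi)$ consists of the vectors of the given level and character in the sum of the members of the local packet. Moreover, for $\ell\in\Sigma_0\setminus\{p\}$:
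\begin{itemize}
\item if $w|\ell$, then $r_\Pi|_{G_w}=r_{1,w}\oplus r_{2,w}$, with summands lifting $\rhobar\psi$ and $(\rhobar\psi)^\perp$;
\item $J_\ell(\Pi)$ is isomorphic to the space of vectors of level $U'_\ell$ and nebentypus $\eta$ in the generic representation attached to $(r_{1,w}\psi^{-1})_{w|\ell}$.
\end{itemize}
\end{proposition}

\begin{proof}
There is no cuspidal cohomology for $\GL_2$ when $a\neq b$, which gives the first assertion. The second follows from \eqref{vanishing}. So $H\otimes\Qpbar$ is interior, and is computed by the discrete spectrum. By (H1) the representation $\rhobar$ is not conjugate self-dual up to twist. Hence every Arthur parameter which occurs consists of a single cuspidal representation $\Pi$ of $\GL_4$. By \cite{mok} each member of its packet has multiplicity one. The archimedean packet consists of six discrete series, each contributing one dimension. The representation $\Pi$ is tempered and $r_\Pi$ satisfies local-global compatibility (see \cite{ca} and its references).

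The local decomposition follows from the disjointness of the residual eigenvalues modulo $k_0^\times$. So the tempered local parameter comes from the Levi factor of $P$ and has trivial component group, and its packet is a single irreducible induced representation. By Casselman's theory, the part of its $\wt U_\ell$-isotypic vectors on which $u_\ell$ is invertible is the space of $U'_\ell$-isotypic vectors in its Jacquet module. By the geometric lemma, one term of the Jacquet module is the inducing representation. In every other term, part of the parameter of $r_1$ is replaced by part of that of $r_2$. This changes the residual eigenvalue of $u_\ell$ by $\psi_1(\ell)^{\pm4}$ or $\psi_1(\ell)^{\pm8}$ modulo $k_0^\times$, so these terms vanish at $\gM$.
\end{proof}

Suppose $H\ne0$, and let $T$ be the algebra generated on $H$ by the good Hecke operators at split primes. It is local, reduced and flat, and is generated by the values of the pseudocharacter $\tr r=(\tr r_\Pi)_\Pi$. By \cite[Theorem 1.4.4]{bc}, the image of $T[G_F]$ in $\prod_\Pi\mathrm{End}(r_\Pi)$ has the form
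$$\CA=\begin{pmatrix}M_2(T)&M_2(B)\\ M_2(C)&M_2(T)\end{pmatrix}$$
for fractional ideals $B$ and $C$. We recall from \cite[\S1.5]{bc} that $I=BC$ is the smallest ideal modulo which $\tr r$ is a sum of lifts of the two residual traces, and that the decomposition is unique. So the diagonal blocks give representations $\rho_1$ and $\rho_2\cong\rho_1^\perp$ over $T/I$, and the traces of $\rho_1$ generate $T/I$. Furthermore, for a quotient $T'$ of $T/I$ the upper right block gives an injection
\begin{equation}\label{ext}
\Hom_T(B,T')\hookrightarrow H^1(G_F,\Hom(\rho_2,\rho_1)\otimes T'),
\end{equation}
and similarly for $C$. The resulting extensions are $\CA$-modules, as are $\rho_1$ and $\rho_2$. Their finite quotients are therefore torsion crystalline at $v$ and $\bar v$, with $h$ depending only on $\wt V$.

Finally suppose that $H^2(U',W)$ is a Hecke subquotient of $H^4(X_P,\wt V)_\gm$. By \eqref{onto} we obtain a map $T\to\T$ sending $\tr r$ to the trace of $\rho_\T\psi\oplus(\rho_\T\psi)^\perp$. It kills $I$ and carries $\rho_1$ to $\rho_\T\psi$.

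\subsection{Local-global compatibility}\label{compat}

\begin{lemma}\label{modp}
There is an $h$ such that, for every $U'$ and every Serre weight $\sigma$, the representation $\rho_\T$ attached to $H^2(U',\sigma)$ is torsion crystalline at $v$ and $\bar v$.
\end{lemma}

\begin{proof}
Take $t=0$ and put $W_n=k[\GL_4(\Z/p^n)]$. On $H^j(N_0,\,\cdot\,)$ the projection $W_{n+1}\to W_n$ is a sum of corestrictions from $p^{n+1}N_0$ to $p^nN_0$, so it vanishes for $j<4$. By \eqref{leray}, the map $W_3\to W_1$ is zero on $H^3(X_P,\,\cdot\,)_\gm$.

Polynomials are dense in the continuous functions on $\GL_4(\Z_p)$. By duality $W_3$ is a quotient of a lattice $L$ in an algebraic representation. If $D$ is the degree of a power of a Dickson invariant of $\GL_4(\F_p)$, then $k$ is a quotient of $(\Sym^D\CO^4)^\vee$. Tensoring $L$ with this lattice for large $D$, we may assume that $L[1/p]$ is asymmetric.

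Let $\wt V$ be the kernel of $L\to W_1$. The connecting map embeds $H^3(X_P,W_1)_\gm$ in $H^4(X_P,\wt V)_\gm$. By Shapiro's lemma $\CH^1(W_1)$ is non-zero and free over $k[\GL_2(\CO_F/p)]$, so it surjects onto $\sigma$. Thus $H^2(U',\sigma)$ is a subquotient of $H^4(X_P,\wt V)_\gm$, and the lemma follows.
\end{proof}

We call $\lambda$ \emph{unbalanced} if $|a-b|\ge3$. For such a weight we choose $t$ so that the two pairs in \eqref{kostant} are nested, with $h_2=h_1+1$. Then $h_4\geq h_3+2$, so $\mathbf h$ is asymmetric and its six two-element subsets have distinct sums. Fix a lattice $\wt V$ with label $\mathbf h$, and let $V$ be the image of $\CH^2(\wt V)$ in $V_\lambda[1/p]$. By \eqref{leray}, $H^2(U',V)$ is a subquotient of $H^4(X_P,\wt V)_\gm$.

\begin{lemma}\label{unbalanced}
Let $\lambda$ be unbalanced. There is a quotient $R'$ of $R^\square_v\hot R^\square_{\bar v}$, with $R'[1/p]$ a quotient of $(R_v^\lambda\hot R_{\bar v}^\lambda)[1/p]$, such that for every $U'$ the representation $\rho_\T$ attached to $H^2(U',V)$ is of type $R'$ above $p$ and is minimal at each $w|\gn$.
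\end{lemma}

\begin{proof}
Let $R'$ be the largest quotient of $R_v^{[h]}\hot R_{\bar v}^{[h]}$ on which the trace of $\rho\psi\oplus(\rho\psi)^\perp$ at $v$ factors through $P^{\mathbf h}$ and $\det\rho|_{I_v}=\epsilon^{-(2a'+a+1)}$. For suitable $h$ the representation $\rho_\T$ is of type $R'$. Indeed the condition on the trace holds over the reduced flat ring $T$, and the determinant is given by the central character of $V$. At a $\Qpbar$-point of $R'$, Lemma~\ref{sen} shows that the weights of $\rho\psi$ at $v$ form a subset of $\mathbf h$. This subset is determined by its sum, and its complement determines the weights at $\bar v$. So $R'[1/p]$ is a quotient of the factor of Hodge type $\lambda$.

Now let $w|\gn$. A Frobenius lift at $w$ generates a $T$-subalgebra of $\CA$. By Hensel's lemma this contains an idempotent $\varepsilon$ which cuts out $r_{1,w}$ in each $r_\Pi$. It commutes with $G_w$ and is conjugate to the idempotent of the first block. We obtain a representation of $G_w$ in $\varepsilon\CA\varepsilon\cong M_2(T)$ lifting $\rho_1|_{G_w}$. Its twist by $\psi^{-1}$ is minimal at every $\Qpbar$-point of $T$ by Proposition~\ref{lifts}, and is therefore minimal.
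\end{proof}

\subsection{Patching}\label{patching}
Let $\Sigma$ be a finite set of primes containing $p$ and those at which $F$ or $\rhobar$ ramifies, and let $s$ be the number of places of $F$ above $\Sigma$. For $i\ge1$ choose a set $Q_i$ of $n_0$ split primes $q\equiv1\bmod p^i$, where $n_0$ is independent of $i$, such that the places above $Q_i$ are Taylor--Wiles places killing the dual Selmer group of $\ad\rhobar$.

Given $\psi$, we can also require $\bar r$ to have four distinct Frobenius eigenvalues at these primes. To see this, let $L/F$ be cut out by $\bar r$ and $\mu_{p^i}$. The joint projective image of $\rhobar$ and $\rhobar^c$ has abelianization killed by $2$, so $\Gal(L/F)$ has a central element acting on $\ad\rhobar(1)$ by a non-trivial scalar. Non-zero classes therefore remain non-zero over $L$. The usual Chebotarev argument then applies to any $\tau$ as in \eqref{elements} with distinct eigenvalues.

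The ring of deformations unramified outside $\Sigma\cup Q_i$ and framed at $\Sigma$ is a quotient of
$$R_\infty=\bigl(\widehat{\textstyle\bigotimes}_{w|\Sigma}R_w^\square\bigr)[[y_1,\dots,y_{4n_0-4}]].$$
Let $\Delta_i$ be the maximal $p$-quotient of $\prod_{q\in Q_i}(\F_q^\times)^4$. Let $S_\infty$ be the power series ring over $\CO[[\Z_p^{4n_0}]]$ in $4s-1$ framing variables, with augmentation ideal $\ga$. It has dimension $d=4n_0+4s$. Let $R_\infty^\lambda$ be the quotient of $R_\infty$ defined by $R_v^\lambda$, $R_{\bar v}^\lambda$ and the $R_w^{\min}$. It is a power series ring over $R_v^\lambda\hot R_{\bar v}^\lambda$, of dimension $d-1$ if non-zero.

We patch along a non-principal ultrafilter, writing $\ulim$ for the limit of a sequence of finite objects of bounded size. Perfect complexes $K_i$ of $\CO[\Delta_i]$-modules, with $\dim H^*(K_i\otimes^{\mathbf L}k)$ bounded, give a perfect complex $K_\infty$ over $S_\infty$ with
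$$H^j(K_\infty)=\varprojlim_J\ \ulim H^j(K_i\otimes^{\mathbf L}S_\infty/J),$$
where $J$ runs over open ideals. Applied to the localized Bianchi complexes of Taylor--Wiles level $Q_i$, this gives complexes $K_\infty(W)$. We put $M_\infty(W)=H^2(K_\infty(W))$. The following properties are standard (\cite{cg}, \cite[\S6.5]{acc}, \cite{gn}).
\begin{itemize}
\item The functor $K_\infty$ takes short exact sequences to triangles, and $M_\infty(W)/\ga=H^2(U,W)$.
\item If $W$ is free over $\CO$ (resp.\ $k$), then $K_\infty(W)$ consists of two free modules over $S_\infty$ (resp.\ $S_\infty/\varpi$), in degrees $1$ and $2$. They have the same rank, since cuspidal cohomology has Euler characteristic zero.
\item $M_\infty(W)$ is a finite $R_\infty$-module. Up to a nilpotent ideal, $S_\infty$ acts on it through a map $S_\infty\to R_\infty$ given by the framings and by inertia at $Q_i$ \cite[Theorem 3.1.1]{acc}.
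\end{itemize}

\begin{proposition}\label{mcm}
We have $H^1(K_\infty(W))=0$ for all $W$, so $M_\infty$ is exact. For every weight $\lambda$, $M_\infty(V_\lambda)$ is zero or a maximal Cohen--Macaulay $R_\infty^\lambda$-module.
\end{proposition}

\begin{proof}
By Lemmas~\ref{wach} and~\ref{modp}, a Serre weight $\sigma$ has
$$\dim M_\infty(\sigma)\le(4s+2)+(4n_0-4)=d-2.$$
So $M_\infty(\sigma)$ is torsion over $S_\infty/\varpi$, and the differential of $K_\infty(\sigma)$ is injective. The first assertion follows by d\'evissage and Nakayama's lemma. It implies that $M_\infty(V_\lambda)$ is $\CO$-flat, and is zero or Cohen--Macaulay of dimension $d-1$.

If $\lambda$ is unbalanced, then $M_\infty(V_\lambda)\subset M_\infty(V)[1/p]$ is an $R^\lambda_\infty$-module by Lemma~\ref{unbalanced}. In general \eqref{dickson} embeds $M_\infty(V_\lambda)/p^n$ in $M_\infty(V_{\lambda'})/p^n$ for an unbalanced $\lambda'$ with the same component at $v$. As $n$ is arbitrary, the conditions at $v$ and away from $p$ hold on $M_\infty(V_\lambda)$. The condition at $\bar v$ follows by symmetry.
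\end{proof}

\section{The bound on the multiplicity}

We will prove the following in sections~\ref{twist}--\ref{selmerproof}.

\begin{proposition}\label{rank}
Let $\lambda$ be unbalanced. We can choose $\CO$, $\Sigma$ and the $Q_i$ so that $M_\infty(V_\lambda)$ has length at most one at every minimal prime of $R_\infty^\lambda$.
\end{proposition}

We first deduce Theorem~\ref{main}. By symmetry assume $a\le b$. Put $\sigma=V_\lambda/\varpi$, and apply the proposition to the unbalanced weight $\lambda'=(a,a';b+p+1,b'-1)$. At a generic point $z$ of $\Spec R_\infty^\lambda/\varpi$, exactness and Lemma~\ref{theta} give
\begin{align*}
\delta\cdot\len M_\infty(\sigma)_z&\le\len(M_\infty(V_{\lambda'})/\varpi)_z\\
&\le\len(R_\infty^{\lambda'}/\varpi)_z=\delta\cdot\len(R_\infty^\lambda/\varpi)_z .
\end{align*}
So $M_\infty(\sigma)$ has Hilbert--Samuel multiplicity at most $\mu_\lambda(\rhobar)$. The minimal number of generators of a Cohen--Macaulay module is at most its multiplicity, and the first assertion of the theorem follows.

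If $a,b\le p-3$ and $H_\lambda\neq0$, then $R_\infty^\lambda$ is regular and $M_\infty(V_\lambda)$ is free of rank one over it. As $R_\infty^\lambda$ is reduced, the two actions of $S_\infty$ coincide. Hence $H_\lambda$ is free of rank one over $R_\infty^\lambda/\ga$. The action factors through surjections $R_\infty^\lambda/\ga\to R^\lambda\to\T$, which must be isomorphisms. This proves the second assertion.

\subsection{The refinement of the twist}\label{twist}
Fix an unbalanced $\lambda$, and $t$, $\wt V$, $V$ as in section~\ref{compat}. Let $\nu$ be the number of geometric irreducible components of $(R_v^\lambda\hot R_{\bar v}^\lambda)[1/p]$. Choose $e$ so large that the field $k_1$ generated by the residual values of $\psi_1^2$ has more than $8\nu$ elements. Choose a coefficient ring $\CO_0$ containing the values of $\psi$, over which the components are defined and have points $x_1,\dots,x_\nu$. Choose $m$ such that $\zeta_{p^m}-1$ has smaller valuation than a uniformizer $\varpi_0$ of $\CO_0$, and take $\CO\supset\CO_0[\zeta_{p^m}]$.

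For a lift $\rho$ of $\rhobar$ put
$$A(\rho)=\Hom((\rho\psi)^\perp,\rho\psi)=\rho\psi\otimes(\rho\psi)^c\otimes\epsilon^3,$$
and let $W$ be $A(\rhobar)$ or its dual. By (H1) it is absolutely irreducible. It has two extensions $W^\pm$ to $G_\Q$, on which $c$ has invariants of dimensions $1$ and $3$. By the choice of $\psi$, the cohomology of $W$ vanishes at the places above $\Sigma_0\cup\{\ell_1\}$ not dividing $p$, and $H^0(G_v,W)=0$.

The point $x_j$ gives a crystalline lift of $W|_{G_v}$. Since the pairs in \eqref{kostant} are nested, this lift has two positive and two negative Hodge--Tate weights. Its $H^1$ is torsion-free, and its $H^1_f$ is a saturated submodule of rank $2$. The reduction of the latter is a plane $L_j\subset H^1(G_v,W)$.

Let $Q_0$ be a finite set of split primes $q\equiv1\bmod p^m$, outside $\Sigma_0\cup\{\ell_1\}$, at which $1$ is a simple eigenvalue of Frobenius on $A(\rhobar)$. Let $\chi=\prod_{q\in Q_0}\chi_q$, where $\chi_q$ has conductor $q$ and order $p^m$, and choose Frobenius lifts $\phi_q$ with $\chi(\phi_q)=1$. The space $H^1(G_q,W)$ has dimension $2$. The classes vanishing on $\langle\phi_q\rangle$ form a line different from the unramified one. Define $\Sel_j(W^\pm)\subset H^1(G_\Q,W^\pm)$ by this line at $q\in Q_0$, by $L_j$ at $p$, and by the unramified condition elsewhere. Put
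$$\Sel_j(W)=\Sel_j(W^+)\oplus\Sel_j(W^-)\subset H^1(G_F,W).$$
In section~\ref{selmerproof} we will prove:

\begin{lemma}\label{selmer}
We can choose $Q_0$ and $\chi$, with $\chi(p)=1$, so that $\dim\Sel_j(W)=1$ for all $j$ and for both choices of $W$.
\end{lemma}

We fix such a choice, take $\Sigma=\Sigma_0\cup\{\ell_1\}\cup Q_0$, and choose the $Q_i$ as in section~\ref{patching}, with distinct eigenvalues for $\bar r$.

\subsection{Patching on the unitary group}
We now apply section~\ref{existence} with $\psi\chi$ in place of $\psi$, and with the following level. At $\ell_1$ and at the primes of $Q_0$ we use the Siegel parahoric, with the tame character given by $\psi\chi\circ\det$. This character is different on the two blocks of $\GL_4$. Its Hecke algebra is therefore the spherical Hecke algebra of the Levi factor \cite{bk}, which is commutative, and so $\dim J_\ell(\Pi)\le1$.

At $q\in Q_i$ we use the Taylor--Wiles subgroup of the Iwahori of $\GL_4$, and we localize at the eigenvalues of the positive torus operators matching those chosen for $\GL_2$. As the four residual eigenvalues are distinct, again $\dim J_q(\Pi)\le1$. The same bound holds at $\ell\in\Sigma_0$, by Proposition~\ref{lifts} and the theory of newforms.

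Let $\wt K_i$, $\wt K_{c,i}$ and $\partial_i$ be the localized complexes computing the cohomology of $\wt V$ on $X$, with compact support, and on the boundary. They are perfect over $\CO[\Delta_i]$. Modulo the augmentation ideal they are summands of the corresponding complexes without level at $Q_i$ (cf.\ \cite[Lemma 6.5.8]{acc}). So they patch to complexes $\wt K_\infty$, $\wt K_{c,\infty}$ and $\partial_\infty$. Let $T_i$, $B_i$, $C_i$ and $I_i$ be attached to $H^4(\wt K_i)$ as in section~\ref{existence}. We have
\begin{equation}\label{multone}
H^4(\wt K_i)\otimes\Qpbar=\bigoplus_\Pi W_\Pi ,
\end{equation}
with one summand for each $\Qpbar$-point of $T_i$. The group $\Delta_i$ acts through the inertial characters of the $r_\Pi$ at $Q_i$, and hence, by Hensel's lemma, through $T_i$.

By \eqref{ext}, the numbers of generators of $B_i$, $C_i$ and $I_i$ are bounded independently of $i$. The representation $\rho_1(\psi\chi)^{-1}$ makes $T_i/I_i$, with the framing variables adjoined, a quotient of $R_\infty$. So after adjoining these variables we may form the complete Noetherian local $S_\infty$-algebra
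$$T_\infty=\varprojlim_n\ \ulim\, T_i/\gm_{T_i}^n,$$
and likewise finite $T_\infty$-modules $B_\infty$ and $C_\infty$. Let $I_\infty$ be the image of $B_\infty\otimes C_\infty$ in $T_\infty$. Then $T_\infty/I_\infty$ is a quotient of $R_\infty$ which is of type $R^{[h]}$ at $v$ and $\bar v$.

By \eqref{vanishing}, $\wt M=H^4(\wt K_\infty)$ is a submodule of a free $S_\infty$-module. On the other hand $\partial_\infty\otimes^{\mathbf L}(S_\infty/\ga)[1/p]$ is acyclic by Proposition~\ref{lifts}, so $H^*(\partial_\infty)$ is torsion over $S_\infty$.

\begin{lemma}\label{acts}
The ring $T_\infty$ acts on $\wt M$, and there is a $T_\infty$-linear surjection $\wt M\to M_\infty(V)$.
\end{lemma}

\begin{proof}
Sequences of Hecke operators with coefficients in $S_\infty$ act on all the patched modules, and the ring they form surjects onto $T_\infty$. Since $\wt K_{c,i}$ has top degree $4$, its $H^4$ commutes with base change. The map $H^4(\wt K_{c,\infty})\to\wt M$ therefore factors through the module obtained by patching the images of the maps $H^4(\wt K_{c,i})\to H^4(\wt K_i)$. These images are $T_i$-modules. So a sequence which vanishes in $T_\infty$ kills a submodule of $\wt M$ with torsion quotient, and hence kills $\wt M$.

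By \eqref{onto}, applied with coefficients $\wt V\otimes S_\infty/J$, the module $\wt M$ surjects onto the patched $H^4$ of $X_P$. By the patched form of \eqref{leray} and Proposition~\ref{mcm}, the latter is $M_\infty(\CH^2(\wt V))$, which surjects onto $M_\infty(V)$.
\end{proof}

To remove the factor $6$ in \eqref{multone} we use the action of $G_F$ on the \'etale cohomology of $X$, which commutes with the Hecke operators. Choose $g\in G_F$ as in \eqref{elements}, with $g_1$, $g_2$ and $\omega$ of orders $p-1$, $p+1$ and $e$. Then $\wedge^2\bar r(g)$ has six distinct eigenvalues. Each $\Pi$ in \eqref{multone} is stable. So by Morel \cite[Theorem 7.3.1]{mo}, the eigenvalues on $W_\Pi$ of Frobenius at almost every split prime are proportional to its eigenvalues on $\wedge^2r_\Pi$. By density the same holds for $g$. Hence \emph{the eigenvalues of $g$ on each $W_\Pi$ are distinct modulo the maximal ideal.}

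By Pink's description of the cohomology at the cusps \cite{pi}, the Galois action on the cohomology of $X_P$ is induced by the cyclotomic character and the central factor $\mathbf G_m$ of the Levi. The units of this factor lie in our level subgroup, so they act only through the coefficients, and they act on $V$ by a character. The surjection of Lemma~\ref{acts} therefore carries $g$ to a scalar $u\in\CO^\times$. We write a superscript $u$ for the summand on which $g-u$ is topologically nilpotent. Thus
\begin{equation}\label{quotient}
\wt M^u\onto M_\infty(V),\qquad\dim W_\Pi^u\le1 .
\end{equation}

\subsection{Conclusion of the argument}
Let $\xi$ be a minimal prime of $R_\infty^\lambda$ in the support of $M_\infty(V_\lambda)$. It does not contain $p$, so we may replace $V_\lambda$ by $V$. We regard $\xi$ also as a prime of $T_\infty$ containing $I_\infty$.

\begin{lemma}\label{principal}
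The maximal ideal of $T_{\infty,\xi}$ is principal.
\end{lemma}

\begin{proof}
The quotient of $R_\infty[1/p]$ of type $R^{[h]}$ at $v$ and $\bar v$ is generically reduced, and $\xi$ is one of its minimal primes by a comparison of dimensions. So $(T_\infty/I_\infty)_\xi$ is a field, and it suffices to prove that $B_\infty$ and $C_\infty$ are cyclic at some specialization of $\xi$.

The component defined by $\xi$ has an $\CO$-point $x$ which is one of the $x_j$ above $p$, and whose unramified components above $Q_0$ are defined over $\CO_0$. Suppose that $\dim B_\infty\otimes_xE\ge2$. There is then an $x$-linear surjection $B_\infty\to\CO^2$. For each $n$ we can therefore find an index $i$, a homomorphism $T_i/I_i\to\CO/\varpi^n$, and a compatible surjection $B_i\to(\CO/\varpi^n)^2$. The resulting deformation $\rho_n$ of $\rhobar$ agrees with $x$ modulo $\varpi^n$ at all places above $\Sigma$. By \eqref{ext} we obtain two classes in $H^1(G_F,A(\rho_n)\otimes\chi^2)$ whose reductions in $H^1(G_F,W)$ are linearly independent, where $W=A(\rhobar)$. We claim that for large $n$ these reductions lie in $\Sel_j(W)$, which contradicts Lemma~\ref{selmer}.

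The classes are unramified outside $\Sigma\cup Q_i$. The cohomology of $W$ vanishes above $Q_i$, because the eigenvalues of $\bar r$ there are distinct and $q\equiv1\bmod p$. So only $p$ and $Q_0$ need to be considered.

At $v$ the classes define torsion crystalline extensions. Suppose that, for every $n$, some such extension modulo $\varpi^n$ had reduction outside $L_j$. By compactness there would be an extension over $\CO$ with reduction outside $L_j$, all of whose finite quotients are torsion crystalline. It would be crystalline, contrary to the definition of $L_j$. The same argument applies at $\bar v$.

Above $q\in Q_0$, only one summand of $A(\rho_n)\otimes\chi^2$ has cohomology. It has rank one, $\phi_q$ acts on it by some $\alpha\equiv1\bmod\varpi_0$, and a generator $\gamma$ of tame inertia acts by a primitive $p^m$-th root of unity $\zeta$. Since $q\equiv1\bmod p^m$, the tame relation shows that any cocycle $z$ satisfies
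$$(\zeta-1)z(\phi_q)=(\alpha-1)z(\gamma).$$
As $\zeta-1$ has smaller valuation than $\varpi_0$, we have $z(\phi_q)\equiv0\bmod\varpi$ for large $n$. This proves the claim. The argument for $C_\infty$ is the same, with $W$ replaced by its dual.
\end{proof}

The module $M_\infty(V)$ is torsion over $S_\infty$, so $\xi$ contains a non-zero element of $S_\infty$. This element acts injectively on $\wt M^u_\xi$, which is non-zero by \eqref{quotient}. It follows from Lemma~\ref{principal} that $T_{\infty,\xi}$ is a discrete valuation ring and that $\wt M^u_\xi$ is free over it, say of rank $\kappa$. Since $\xi$ kills $M_\infty(V)_\xi$, Proposition~\ref{rank} will follow from \eqref{quotient} once we show that $\kappa=1$.

Let $\mathfrak q$ be the minimal prime of $T_\infty$ contained in $\xi$. It is an associated prime of $\wt M^u$, so $T_\infty/\mathfrak q$ is a finite extension of $S_\infty$. Choose $f\notin\mathfrak q$ such that $T_\infty[1/f]=(T_\infty/\mathfrak q)[1/f]$ and $\wt M^u[1/f]$ is free of rank $\kappa$ over this ring. Choose a non-zero $f_0\in S_\infty$ which kills $H^*(\partial_\infty)$ and is divisible by $f$ in $T_\infty/\mathfrak q$. Characters of finite order are Zariski dense. So there is a homomorphism $\vartheta:S_\infty\to\CO'$, of finite order on $\Z_p^{4n_0}$, with $\vartheta(f_0)\ne0$; here $\CO'$ is the ring of integers of a finite extension $E'$ of $E$. Let $y$ be a point of $T_\infty/\mathfrak q$ above $\vartheta$. Then
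\begin{equation}\label{free}
\dim(\wt M^u\otimes_\vartheta E')_y=\kappa\cdot\dim(T_\infty\otimes_\vartheta E')_y ,
\end{equation}
and these dimensions are finite and non-zero.

For large $i$ put $H_i^\vartheta=H^4(\wt K_i\otimes^{\mathbf L}_\vartheta\CO')^u$, and let $T_i^\vartheta$ be its Hecke algebra. Both are free over $\CO'$ of bounded rank. By \eqref{multone} and \eqref{quotient} they are isomorphic as modules after inverting $p$, so every Hecke operator has the same trace on both. This equality of traces passes to the patched modules $H^\vartheta_\infty$ and $T_\infty^\vartheta$. After inverting $p$, their generalized eigenspaces at $y$ thus have the same dimension.

After inverting $f_0$, the complexes $\wt K_{c,\infty}$ and $\wt K_\infty$ are isomorphic. By \eqref{vanishing} they then reduce to a projective module in degree $4$. The map
$$H^4(\wt K_{c,\infty}\otimes^{\mathbf L}_\vartheta\CO')^u\to H^4(\wt K_\infty\otimes^{\mathbf L}_\vartheta\CO')^u$$
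factors through $H_\infty^\vartheta$, so $\wt M^u\otimes_\vartheta E'$ is a quotient of $H_\infty^\vartheta[1/p]$. Since $T_\infty^\vartheta$ is a quotient of $T_\infty\otimes_\vartheta\CO'$, we conclude that
$$\dim(\wt M^u\otimes_\vartheta E')_y\le\dim H_\infty^\vartheta[1/p]_y=\dim T_\infty^\vartheta[1/p]_y\le\dim(T_\infty\otimes_\vartheta E')_y .$$
Comparing with \eqref{free} gives $\kappa=1$, as required.

\subsection{Proof of Lemma~\ref{selmer}}\label{selmerproof}
There are $4\nu$ Selmer groups $\Sel_j(W^\pm)$. Let $\Sel$ be one of them and $\Sel^*$ its dual Selmer group. For any $Q_0$, the Greenberg--Wiles formula gives
$$\dim\Sel-\dim\Sel^*=2-\dim H^0(G_\R,W^\pm),$$
which is $1$ for one sign and $-1$ for the other. It therefore suffices to make $\min(\dim\Sel,\dim\Sel^*)$ vanish in all $4\nu$ cases. We start with $Q_0=\emptyset$ and add one prime at a time.

Let $L/\Q$ be the Galois extension generated by the splitting field of $\bar r$, by $\mu_{p^m}$, and by the $p^m$-th roots of $p$ and of the primes already in $Q_0$. Choose $\tau$ as in \eqref{elements}, with $g_1=g_2=\mathrm{diag}(2,1/2)$ and $\omega=1/2$, fixing $\mu_{p^m}$ and all these roots. Its eigenvalues on $A(\rhobar)$ are $1$, $1/4$, $1/4$ and $1/16$. As $p\ge7$, the eigenvalue $1$ is simple.

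Choose a non-zero class in each non-zero group among the $\Sel$ and $\Sel^*$, making at most $8\nu$ classes. Let $z$ be one of them, with coefficients in $W'$. Inertia at $\ell_1$ is central in $\Gal(L/\Q)$ and acts on $W'$ through $\psi_1^{\pm2}$. Hence $H^1(\Gal(L/\Q),W')=0$, and $z(G_L)$ is a non-zero Galois-stable $k_1$-subspace of $W'$. It spans $W'$ over $k$, so its image in the line $W'/(\tau-1)W'$ has more than $8\nu$ elements. The set of $\gamma\in G_L$ with $z(\gamma\tau)\in(\tau-1)W'$ is thus empty or a coset of a subgroup of index greater than $8\nu$, and these sets cannot cover $G_L$. By the Chebotarev theorem there is a new prime $q$, with Frobenius $\tau$ in $\Gal(L/\Q)$, at which all the chosen classes are non-zero.

We add $q$ to $Q_0$. By the definition of $L$, the character $\chi_q$ is trivial at $p$ and at the earlier primes of $Q_0$, so the only local condition that changes is the one at $q$. Relax that condition in both $\Sel$ and $\Sel^*$. By Poitou--Tate duality, the images of the relaxed groups at $q$ are exact annihilators of each other, as are the two unramified lines. There are three cases.
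\begin{itemize}
\item If $\Sel$ and $\Sel^*$ are both non-zero, then both images contain, and hence equal, the unramified line. Imposing a different line lowers both dimensions by one.
\item If $\Sel^*=0$, then the first image contains the unramified line. The second image is therefore unramified, so the relaxed dual group equals $\Sel^*=0$.
\item If $\Sel=0$, then in the same way the relaxed Selmer group is zero.
\end{itemize}
So each minimum decreases if it is positive, and remains zero otherwise. The process terminates, which proves Lemma~\ref{selmer} and completes the proof of Theorem~\ref{main}.\qed

\end{document}
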